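\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{definition}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\frg{{\mathfrak g}}
\newcommand\calP{{\mathcal P}}
\newcommand\calF{{\mathcal F}}
\newcommand\calM{{\mathcal M}}
\newcommand\calK{{\mathcal K}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ht{ht}

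\begin{document}
\title{Continuity of Entropy for Random Walks on Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, among finitely generated subgroups of $\GL_d(\CC)$ with trivial amenable radical, the entropy of a random walk with finite first moment is a continuous function of both the group and the step distribution. As a consequence we identify the Poisson boundary of every such walk.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finitely generated group with a word length $|\cdot|$. Let $\calP(\Lambda)$ be the set of probability measures on $\Lambda$ which have finite first moment and whose support generates $\Lambda$ as a group. We write $\mu_i\to\mu$ when $\sum_g(1+|g|)\,|\mu_i(g)-\mu(g)|\to0$. A measure $\mu\in\calP(\Lambda)$ defines a random walk $X_n=g_1\cdots g_n$, whose steps are independent with law $\mu$.

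\begin{definition}
Let $\rho$ be a homomorphism defined on $\Lambda$, with kernel $N$. The {\it entropy} of the walk on $\rho(\Lambda)\cong\Lambda/N$ is
$$h(\rho,\mu)=h(\Lambda/N,\mu)=\lim_{n\to\infty}\frac{H(\rho(X_n))}n=\inf_{n}\frac{H(\rho(X_n))}n,$$
where $H$ is Shannon entropy.
\end{definition}

Normal subgroups $N_i$ of $\Lambda$ {\it converge} to $N$ if every finite subset of $\Lambda$ meets $N_i$ and $N$ in the same set for all large $i$. I will call a representation $\Lambda\to\GL_d(\CC)$ {\it radical-free} if its image has no non-trivial virtually solvable normal subgroup. By the Tits alternative, this says that the image has trivial amenable radical. Examples are the representations with Zariski-dense image in a semisimple group of adjoint type. Discreteness is never assumed.

Section \ref{main section} contains the proof of our main result:

\begin{theorem}\label{main}
Let $\rho_i:\Lambda\to\GL_d(\CC)$ be radical-free representations whose kernels converge to $N$, and let $\mu_i\to\mu$ in $\calP(\Lambda)$. Then $h(\rho_i,\mu_i)\to h(\Lambda/N,\mu)$.
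\end{theorem}

The first application is to the problem of describing the Poisson boundary of a linear group. Let $\psi:\Lambda\to\GL_r(\QQ)$ be a representation and let $p$ be a place of $\QQ$, with $\QQ_\infty=\RR$. By Oseledets' theorem, the exponential growth rate of $\|\psi(X_n)^{-1}x\|_p$, as a function of the vector $x$, almost surely defines a partial flag in $\QQ_p^r$. Call it the {\it limit flag} $\xi_{\psi,p}$.

\begin{theorem}\label{poisson}
Let $\Gamma$ be a finitely generated linear group in characteristic zero with trivial amenable radical. There are representations $\psi_i:\Gamma\to\GL_{r_i}(\QQ)$, $i\ge1$, with the following property. For every $\mu\in\calP(\Gamma)$, the Poisson boundary of $(\Gamma,\mu)$ is the product, over all $i$ and $p$, of the flag varieties containing the $\xi_{\psi_i,p}$, endowed with the joint law of these flags.
\end{theorem}

The second application says that extra relations rarely cost much entropy. For an irreducible subvariety $Y$ of $\Hom(\Lambda,\GL_d(\CC))$, set $N_Y=\bigcap_{\rho\in Y}\ker\rho$. The {\it generic entropy} $h_Y=h(\Lambda/N_Y,\mu)$ is an upper bound for $h(\rho,\mu)$ on $Y$.

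\begin{theorem}\label{generic}
Fix $\Lambda$, $d$ and $\mu\in\calP(\Lambda)$.
\begin{enumerate}
\item For every $Y$ as above and every $\epsilon>0$, the radical-free $\rho\in Y$ with $h(\rho,\mu)\le h_Y-\epsilon$ lie in a proper Zariski-closed subset of $Y$.
\item The numbers $h(\rho,\mu)$, for $\rho:\Lambda\to\GL_d(\CC)$ radical-free, form a well-ordered set.
\end{enumerate}
\end{theorem}

For example, the group generated by $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ fails to be free for infinitely many $t\in\CC$. Yet for all but finitely many $t$, its simple random walk has entropy within $\epsilon$ of the free value $\frac12\log3$. Corollary \ref{dimension} draws a similar conclusion for the dimension of Furstenberg measures.

Let me compare these statements with earlier work. Entropy is upper semicontinuous (see \cite{aav}), but it is not continuous in general \cite{er}. For a fixed group, continuity in $\mu$ was proved for hyperbolic groups in \cite{ek} and \cite{gmm}. Silva \cite{si} derived it from the continuity of harmonic measures in several cases where the Poisson boundary is known, including Zariski-dense discrete subgroups of $\SL_d(\RR)$. In Theorem \ref{main} the group may vary, and no knowledge of the boundary is needed.

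The Poisson boundary of a discrete matrix group was found by Ledrappier \cite{le} and Kaimanovich (see \cite{ka}). Brofferio and Schapira \cite{bs} treated subgroups of $\GL_r(\QQ)$, and hence groups with algebraic entries. These proofs use the fact that only exponentially many elements have norm or height at most a given exponential. That fails for a group such as $\SL_3(\ZZ[t])$, to which Theorem \ref{poisson} applies. I know of no earlier description of the boundary for this group.

Some hypothesis on the radical is necessary. The wreath product $\ZZ\wr\ZZ^3$ is a group of triangular $2\times2$ matrices depending on three transcendental parameters, and its simple random walk has positive entropy \cite{kv}. It is a limit of its algebraic specializations. For these all Lyapunov exponents vanish, so their entropy is zero by \cite{bs}. I do not treat positive characteristic or measures of infinite first moment.

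The plan comes from Shalen's paper \cite{sh} on generic Margulis numbers. There a hypothetical sequence of exceptional groups is shown to have a limit, of which almost all its terms are quotients by a theorem of J\o rgensen, and information about the limit is carried back along the quotient maps. Theorem \ref{generic} follows this plan, with the generic group $\Lambda/N_Y$ as the limit. Theorem \ref{poisson} uses it in reverse, by presenting $\Gamma$ as a limit of quotients defined over number fields. In both cases Theorem \ref{main} is what carries the information across.

The proof of Theorem \ref{main} uses Breuillard's height gap theorem \cite{br}, and several other ideas are borrowed. Recovering the position of a walk from a little extra information is the pin-down method of \cite{cfft}. Lemma \ref{separator} is a probabilistic counterpart of the separators used by Fujiwara and Sela \cite{fs} to well-order the growth rates of a hyperbolic group. Lemma \ref{straight} is in the spirit of \cite{ams}. The use of all places of a number field to bound entropy from below goes back to Breuillard and Varj\'u \cite{bv}, in the case of the affine group.

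\section{Preliminaries}\label{prelim}

We start with two standard facts about entropy.

\begin{lemma}\label{upper}
There is a constant $C$ such that, for every $\Lambda$-valued random variable $Z$ and every event $E$,
\begin{equation}\label{gibbs}
\PP(E)\,H(Z\mid E)\le C\,\EE\big[(1+|Z|)1_E\big].
\end{equation}
If $\mu_i\to\mu$ and $N_i\to N$, then for each $m$ the entropy of $X_mN_i$ under $\mu_i$ tends to that of $X_mN$ under $\mu$. In particular $\limsup h(\Lambda/N_i,\mu_i)\le h(\Lambda/N,\mu)$.
\end{lemma}

\begin{proof}
For (\ref{gibbs}), apply Gibbs' inequality to the conditional law of $Z$ and a probability measure proportional to $e^{-c|g|}$, with $c$ large.

Now take $E=\{|X_m|>R\}$. The entropy of $X_mN_i$ differs from $\PP(E^c)H(X_mN_i\mid E^c)$ by at most $H(1_E)+C\,\EE[(1+|X_m|)1_E]$. This error tends to $0$ as $R\to\infty$, uniformly in $i$. For fixed $R$ the truncated quantity involves only finitely many elements of $\Lambda$, and so it converges as $i\to\infty$. The last assertion holds because $h$ is an infimum.
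\end{proof}

\begin{lemma}\label{induce}
Let $\Lambda^0$ be a normal subgroup of finite index $I$ in $\Lambda$. There is a map $\mu\mapsto\mu^0$ from $\calP(\Lambda)$ to $\calP(\Lambda^0)$ which preserves convergence and satisfies $\mu^0(1)\ge\frac12$ and
$$h(\Lambda^0/N,\mu^0)=\tfrac I2\,h(\Lambda/N,\mu)$$
for every normal subgroup $N$ of $\Lambda$ contained in $\Lambda^0$.
\end{lemma}

\begin{proof}
Let $\tau\ge1$ be the first return time to $\Lambda^0$, so that $\EE\tau=I$. Let $\mu^0$ be the average of $\delta_1$ and the law of $X_\tau$. Put $W_t=|g_1|+\dots+|g_t|$. Wald's identity gives $\EE W_\tau=I\,\EE|g_1|$, so $\mu^0$ has finite first moment.

The monoid $M$ generated by the support of $\mu$ meets every coset of $\Lambda^0$. By Schreier's lemma, $\Lambda^0$ is generated by those of its elements that have the form $ab^{-1}$ with $a,b\in M$. If $c\in M$ and $bc\in\Lambda^0$, then $ab^{-1}=(ac)(bc)^{-1}$. Hence $M\cap\Lambda^0$ generates $\Lambda^0$, and so does the support of $\mu^0$.

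If $\mu_i\to\mu$, couple the walks so that they agree up to time $\tau$ with probability tending to $1$. The means of $W_\tau$ converge, so these variables are uniformly integrable. It follows that $\mu_i^0\to\mu^0$.

Finally, the $\mu^0$-walk can be realized as $X_{\tau_n}$, where each $\tau_{n+1}$ is, with equal probability, $\tau_n$ or the next return time. Put $t=\lfloor nI/2\rfloor$. Both $W_{\tau_n}/n$ and $W_t/n$ tend to $\frac I2\EE|g_1|$ in $L^1$, so $\EE|X_t^{-1}X_{\tau_n}|=o(n)$. By (\ref{gibbs}), the entropies of $X_tN$ and $X_{\tau_n}N$ differ by $o(n)$.
\end{proof}

Let $\frg$ be a complex semisimple Lie algebra with a Chevalley basis. The identity component $G$ of the matrix group $\Aut(\frg)$ is a product of simple adjoint groups $G_j\subset\SL(\frg_j)$, split over $\QQ$. I will say that $\rho:\Lambda\to\Aut(\frg)$ is {\it admissible} if $\rho(\Lambda)\cap G$ has Zariski-dense projection to each $G_j$, and {\it algebraic} if its matrix entries lie in $\Qbar$.

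\begin{lemma}\label{specialize}
\begin{enumerate}
\item A radical-free representation in $\GL_d(\CC)$ has the same kernel as an admissible representation with $\dim\frg\le d^2$.
\item If $\rho$ is admissible, there are algebraic admissible representations $\rho_i$ in the same group $\Aut(\frg)$ such that $\rho_i^{-1}(G)=\rho^{-1}(G)$, $\ker\rho\subset\ker\rho_i$ and $\ker\rho_i\to\ker\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\bf L$ be the Zariski closure of the image, and let $\frg$ be the Lie algebra of $\bf L$ modulo its solvable radical. The map ${\bf L}\to\Aut(\frg)$ has virtually solvable kernel, and its image contains $G$.

For (2), note that an infinite subgroup of $G_j$ which spans $\End(\frg_j)$ is Zariski-dense, because the Lie algebra of its closure is a non-zero invariant subspace. By Jordan's theorem there is a $J$ such that $J$-th powers commute in every finite subgroup of $G_j$. A dense subgroup spans $\End(\frg_j)$ and contains two elements whose $J$-th powers do not commute. So admissibility of $\rho$ is witnessed by finitely many non-zero elements of the $\Qbar$-algebra $\mathcal R$ generated by its matrix entries. The non-triviality of finitely many given elements $\rho(g)$ is witnessed in the same way. By the Nullstellensatz, some $\Qbar$-algebra homomorphism $\mathcal R\to\Qbar$ kills none of these witnesses. It preserves each component of $\Aut(\frg)$, and composing it with $\rho$ gives $\rho_i$.
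\end{proof}

We turn to heights. For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value on $\QQ$, and put $w_v=[K_v:\QQ_v]/[K:\QQ]$. Let $\|\cdot\|_v$ be the supremum norm on vectors and the associated operator norm on matrices. Set
$$[x]_v=\log^+\|x\|_v,\qquad \Ht(x)=\sum_vw_v[x]_v .$$

\begin{lemma}\label{small}
For every constructible set $Z\subset\Qbar^a\times\Qbar^b$ there is a constant $C$ such that each non-empty fibre $Z_x$ contains a point $y$ with $\Ht(y)\le C(\Ht(x)+1)$.
\end{lemma}

\begin{proof}
By Chevalley's theorem we may choose the coordinates of $y$ one at a time, so assume $b=1$. Then $Z$ is a Boolean combination of finitely many conditions $P(x,y)=0$. Given $x$, consider the roots of those polynomials $P(x,\cdot)$ which are not identically zero. They are bounded in number and have height at most $C(\Ht(x)+1)$. If $Z_x$ contains none of them, then it contains every other point, and hence an integer of bounded size.
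\end{proof}

From here to the end of Section \ref{uniform section}, $G\subset\SL(\frg)$ is simple. For a set $S$ containing $1$, we write $S^n$ for the set of products of $n$ elements of $S$.

\begin{proposition}\label{normalize}
Let $S\ni1$ be a finite set generating the group $\Lambda$. There is a constant $C=C(G,|S|)$ with the following property. Every algebraic $\rho:\Lambda\to G$ with Zariski-dense image can be composed with an automorphism of $G$ so that, for some $\kappa\ge1$ and some $u\in S^C$,
$$\Ht(\rho(s)^{\pm1})\le\kappa\quad(s\in S),\qquad \Ht(\rho(u)^l)\ge l\kappa/C\quad(l\ge1).$$
\end{proposition}

\begin{proof}
Breuillard attaches to a finite set $F\ni1$ of algebraic matrices a conjugation-invariant number $\hat h(F)$. He proves the following \cite[Proposition 1.1, Theorem 1.2, Corollary 1.6]{br}, with constants depending only on the size of the matrices.
\begin{itemize}
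\item If $\langle F\rangle$ has semisimple Zariski closure, then some conjugate of $F$ in the general linear group consists of matrices of height at most $C(\hat h(F)+1)$.
\item If $\langle F\rangle$ is non-amenable and strongly irreducible, then $\hat h(F)\ge1/C$.
\item Some element of $F^C$ has an eigenvalue of height at least $\hat h(F)/|F|^C$.
\end{itemize}
All three apply to $F=\rho(S)$. Apply Lemma \ref{small} to the set of pairs in $\GL(\frg)^S\times G^S$ whose two members are conjugate in $\GL(\frg)$. We obtain $\phi\in\GL(\frg)$ such that $\phi F\phi^{-1}$ lies in $G$ and consists of matrices of height at most $C(\hat h(F)+1)$. By density, $\phi$ normalizes $G$. Take $\kappa$ to be a large constant multiple of $\hat h(F)$. If $\zeta$ is an eigenvalue of $g$, then $\Ht(g^l)\ge l\Ht(\zeta)$, so the third statement provides $u$.
\end{proof}

The last preliminary result is local. For an archimedean place we now let $K_v$ mean $\CC$. We write $x\prec y$ if $x\le C(y+c_v)$, where $C$ depends only on $G$, and $c_v\ge0$ depends only on $G$ and the place of $\QQ$ below $v$ and vanishes for almost all places of $\QQ$. Thus $\sum w_vc_v$ is a constant. A morphism $\phi$ of affine $\QQ$-varieties, fixed in terms of $G$, satisfies $[\phi(x)]_v\prec[x]_v$. If $\phi$ is finite, then the equations of integral dependence give $[x]_v\prec[\phi(x)]_v$ as well.

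Let $T$ be the diagonal torus of $G$, and let $U^\pm$ be the unipotent radicals of opposite Borel subgroups containing it. Let $T^+$ consist of the $t\in T(K_v)$ with $|\alpha(t)|_v\ge1$ for all positive roots $\alpha$. We have the Cartan decomposition $G(K_v)=\calK_vT^+\calK_v$, where $\calK_v$ is the group of integral points or the compact real form. Every $k\in\calK_v$ has $[k]_v\prec0$.

For each fundamental weight choose a positive multiple $\chi_i$ which is a character of $T$. Let $\pi_i$ be the irreducible representation with highest weight $\chi_i$, on a space $V_i$ with a rational basis of weight vectors. Let $e_i$ be the highest basis vector and $f_i\in V_i^*$ its coordinate function. Put
$$\ell_{i,v}(g)=\log\|\pi_i(g)\|_v,\qquad \Delta(g)=\prod_if_i(ge_i).$$
Each $\ell_{i,v}$ is non-negative and subadditive, and $[g]_v\prec\ell_{i,v}(g)\prec[g]_v$ since $\pi_i$ is faithful. For $t\in T^+$ we have $\ell_{i,v}(t)=\log|\chi_i(t)|_v$. Multiplication is an isomorphism from $U^-\times T\times U^+$ onto the big cell $\{\Delta\ne0\}$.

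\begin{definition}
For $A,B\in G(K_v)$, let $\sigma_v(A,B)$ be the infimum of $[x]_v+[y]_v+[z]_v$ over all expressions
$$A=x\,t_1\,y,\qquad B=y^{-1}t_2\,z\qquad(x,y,z\in G(K_v),\ t_1,t_2\in T^+).$$
\end{definition}

This measures the cancellation in the product $AB$.

\begin{proposition}\label{local}
Let $A,B,A',B'\in G(K_v)$.
\begin{enumerate}
\item $\ell_{i,v}(A)+\ell_{i,v}(B)-\ell_{i,v}(AB)\prec\sigma_v(A,B)$.
\item $\sigma_v(A,B)\prec[A]_v$.
\item There are $k,k'\in\calK_v$, depending on $A$ and $B$, such that whenever $a\in G(K_v)$ and $\Delta(kak')\ne0$,
$$\sigma_v(A,aB)\prec[a]_v+\log^+|\Delta(kak')|_v^{-1}.$$
\item If $AB=A'B'$, then
$$[A^{-1}A']_v\prec\sigma_v(A,B)+\sigma_v(A',B')+\sum_i|\ell_{i,v}(A)-\ell_{i,v}(A')|.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Given an expression as in the definition, we have $AB=xt_1t_2z$. Hence the values of $\ell_{i,v}$ at $A$, $B$ and $AB$ agree with the values of $\log|\chi_i|_v$ at $t_1$, $t_2$ and $t_1t_2$, up to errors $\prec[x]_v+[y]_v+[z]_v$. This proves (1).

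Take Cartan decompositions $A=k_1t_1k_2$ and $B=k_3t_2k_4$. The expression $A=(Ak_3)\cdot1\cdot k_3^{-1}$, $B=k_3t_2k_4$ proves (2).

For (3), let $k=k_2$ and $k'=k_3$, and write $k_2ak_3=n^-tn^+$ in the big cell. The sizes $[n^\pm]_v$ and $[t]_v$ are $\prec$ the asserted bound. Put
$$x=k_1(t_1n^-t_1^{-1}),\qquad y=(n^-)^{-1}k_2,\qquad z=t\,(t_2^{-1}n^+t_2)\,k_4 .$$
Then $A=xt_1y$ and $aB=y^{-1}t_2z$. The two conjugations multiply matrix entries by numbers of absolute value at most $1$, so (3) follows.

For (4) we first show that the morphism $\Phi(g)=(ge_i,gf_i)_i$ is finite. The stabilizer of $\Phi(1)$ is the finite group $\bigcap\ker\chi_i\subset T$, so it suffices to show that the orbit is closed. A point $(e_i',f_i')_i$ of its closure satisfies $f_i'(e_i')=1$. Since flag varieties are complete, the lines through the $e_i'$ and the lines through the $f_i'$ determine two Borel subgroups. These are opposite, because the pairings are non-zero. So after translating we may assume that $e_i'$ and $f_i'$ are multiples of $e_i$ and $f_i$. The $\chi_i$ are linearly independent, so an element of $T$ then carries the point to $\Phi(1)$, as required.

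Now take expressions for $(A,B)$ and $(A',B')$, the second with primes. Let $\delta$ be the sum of the six sizes and the numbers $|\ell_{i,v}(A)-\ell_{i,v}(A')|$. By the first paragraph, $\big|\log|\chi_i(t_1/t_1')|_v\big|\prec\delta$. Since $AB=A'B'$, the same holds for $t_1t_2/t_1't_2'$, and hence for $t_2/t_2'$. Consider
$$g=t_1^{-1}(x^{-1}x')\,t_1'=t_2\,(zz'^{-1})\,t_2'^{-1}.$$
The element $t_2'^{-1}$ multiplies $e_i$ by $\chi_i(t_2')^{-1}$, and $t_2$ has norm $|\chi_i(t_2)|_v$ on $V_i$. So the second formula gives $[ge_i]_v\prec\delta$. The element $t_1'$ multiplies $f_i$ by $\chi_i(t_1')^{-1}$, and $t_1^{-1}$ has norm $|\chi_i(t_1)|_v$ on $V_i^*$. So the first formula gives $[gf_i]_v\prec\delta$. As $\Phi$ is finite, $[g]_v\prec\delta$. Finally, $A^{-1}A'=y^{-1}gy'$.
\end{proof}

\section{A uniform estimate}\label{uniform section}

Fix a finite set $S\ni1$ generating $\Lambda$, and measure word length by $S\cup S^{-1}$. Fix $p_0>0$ and a family $\calM\subset\calP(\Lambda)$ such that
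\begin{itemize}
\item $\mu(s)\ge p_0$ for all $s\in S$ and $\mu\in\calM$;
\item $\sum_{|g|>R}|g|\,\mu(g)\to0$ as $R\to\infty$, uniformly for $\mu\in\calM$.
\end{itemize}
Then $\PP(X_n=g)\ge p_0^n$ for $g\in S^n$, and the variables $|X_n|/n$ form a uniformly integrable family.

Let $\mu\in\calM$, and let $\rho:\Lambda\to G$ be algebraic with Zariski-dense image. A constant or a rate of convergence is {\it uniform} if it is independent of $\mu$ and $\rho$. The letters $C$ and $c$ denote positive uniform constants, and $L(\eta)$ denotes one that may also depend on $\eta$. All may change from line to line. The aim of the section is:

\begin{proposition}\label{pin}
For every $\epsilon>0$ there is a uniform $m_0$ such that
$$H\big(\rho(X_m)\mid\rho(X_n)\big)\le\epsilon m\qquad\text{whenever } m\ge m_0\text{ and }n\ge3m.$$
\end{proposition}

We may assume that $\rho$ is as in Proposition \ref{normalize}, with entries in a number field $K$. We write $g$ for $\rho(g)$ when no confusion can result. For a function $\phi$ of the places of $K$, put $\int\phi=\kappa^{-1}\sum_vw_v\phi_v$. Set
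$$[g]=\int[g]_v=\Ht(g)/\kappa,\qquad\sigma(A,B)=\int\sigma_v(A,B).$$
The {\it profile} $\ell(g)$ is the function $(i,v)\mapsto\ell_{i,v}(g)$, and we give such functions the norm $\|\phi\|_1=\sum_i\int|\phi_{i,v}|$. Since $\kappa\ge1$, a relation $x\prec y$ integrates to $\int x\le C(\int y+1)$. In particular each of $[g]$, $[g^{-1}]$ and $\|\ell(g)\|_1$ is bounded by a constant times any other, plus a constant. Also $[gg']\le[g]+[g']$ and $[g]\le|g|$.

Let $\calF$ be the span over $\Qbar$ of the constants and the two-sided translates of $\Delta$. It has a finite basis $\phi_1,\dots,\phi_D$ defined over $\QQ$.

\begin{lemma}\label{escape}
The supremum of $\PP(\phi(X_n)=0)$ over $0\ne\phi\in\calF$ tends to $0$ uniformly as $n\to\infty$.
\end{lemma}

\begin{proof}
For a subspace $U\subset\calF$, let $Z(U)\subset G$ be its common zero set, and let $U_a=\{\phi(a\,\cdot):\phi\in U\}$. Let $\alpha_r(n)$ be the supremum of $\PP(X_n\in Z(U))$ over the subspaces of dimension $r$. The identity
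\begin{equation}\label{convolve}
\PP(X_{n+L}\in Z(U))=\sum_a\PP(X_L=a)\,\PP(X_n\in Z(U_a))
\end{equation}
shows that $\alpha_r$ is non-increasing. We have $\alpha_D=0$. Assuming that $\alpha_{r+1}\to0$ uniformly, with $r\ge1$, we prove the same for $\alpha_r$.

Let $U$ have dimension $r$, with $Z(U)\ne\emptyset$. Then $U$ is not invariant under $G$. As $G$ is connected and $\rho(\Lambda)$ is dense, the $\Lambda$-orbit of $U$ is infinite. So the sets $\{U_a:a\in S^L\}$ increase strictly with $L$, and we may choose $L$ distinct translates $U_a$ with $a\in S^L$.

Any two of their zero sets meet in a set of probability at most $\alpha_{r+1}(n)$. Once $L^2\alpha_{r+1}(n)\le1$, the $L$ probabilities $\PP(X_n\in Z(U_a))$ have sum at most $2$, so one of them is at most $2/L$. By (\ref{convolve}),
$$\big(\alpha_r(n+L)-2/L\big)^+\le(1-p_0^L)\,\big(\alpha_r(n)-2/L\big)^+ .$$
Thus $\alpha_r(n)\le3/L$ after a uniform time. Since $L$ is arbitrary, the induction is complete.
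\end{proof}

Becker and Breuillard \cite{bb} prove a much stronger, exponential, estimate of this kind.

\begin{lemma}\label{straight}
For every $\eta>0$, every $A\in\Lambda$ and every $n\ge L(\eta)$,
$$\EE\,\sigma(A,X_n)\le\eta[A]+L(\eta).$$
\end{lemma}

\begin{proof}
Choose a uniform $L$ for which the supremum in Lemma \ref{escape} is at most $\eta$. Choose a uniform ball $\Omega\subset\Lambda$ with $\PP(X_L\notin\Omega)\le\eta$. Put
$$\beta_v=\sum_{a\in\Omega}[a]_v+\sum_M[M^{-1}]_v,$$
where $M$ runs over the invertible matrices $(\phi_j(a_i))_{1\le i,j\le D}$ with $a_1,\dots,a_D\in\Omega$. Then $\int\beta\le L(\eta)$.

Write $X_n=aB$ with $a=X_L$, and condition on $B$, which is independent of $a$. Fix $v$, take $k,k'$ from Proposition \ref{local}(3), and expand $\phi(g)=\Delta(kgk')$ as $\sum_j\lambda_j\phi_j(g)$. Since $\phi(k^{-1}k'^{-1})=1$, we have $\log\|\lambda\|_v\ge-c_v$ for a suitable choice of the $c_v$.

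Call $a\in\Omega$ {\it bad} if $\log|\phi(a)|_v<-\beta_v-c_v$. If $D$ bad elements gave an invertible matrix $M$, the formula $\lambda=M^{-1}(\phi(a_i))_i$ would contradict the bound on $\lambda$. So some non-zero function in $\calF$ vanishes at all the bad elements. Therefore $a$ is bad or outside $\Omega$ with probability at most $2\eta$.

In that event we use Proposition \ref{local}(2), and otherwise (3). This gives
$$\EE\,\sigma_v(A,X_n)\prec\eta[A]_v+\beta_v .$$
Integrate, and replace $\eta$ by a small multiple of itself.
\end{proof}

\begin{lemma}\label{drift}
\begin{enumerate}
\item For all uniformly large $t$ we have $\PP([X_t]\ge ct)\ge c$.
\item There are non-random functions $P_t$ such that $\EE\|\ell(X_t)-P_t\|_1/t\to0$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f(t)=\EE\|\ell(X_t)\|_1$ is subadditive and at most $Ct$. Put $\lambda=\lim f(t)/t=\inf f(t)/t$. Proposition \ref{local}(1) and Lemma \ref{straight} give
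$$f(t+n)\ge f(n)+(1-\eta)f(t)-L(\eta)\qquad(n\ge L(\eta)).$$
Iterating with $t$ fixed, we find
\begin{equation}\label{rate}
\lambda t\ge(1-\eta)f(t)-L(\eta)\qquad\text{for all }t\ge1 .
\end{equation}
In particular $f(t)/t\to\lambda$ uniformly.

Next we show that $\lambda\ge c$. Let $R$ be given, and take $u$ from Proposition \ref{normalize}. For a uniform $l$ depending on $R$, the size $[u^l]$ is so large that $\max([g],[gu^l])\ge R$ for every $g$. For a uniform $n$ depending on $R$, the first $n$ steps contain a consecutive block with product $u^l$ with probability at least $\frac12$. So the first time $\tau$ at which $[X_\tau]\ge R$ satisfies $\PP(\tau\le n)\ge\frac12$. On this event
$$R\le[X_n]+[(X_\tau^{-1}X_n)^{-1}].$$
Taking expectations and using the Markov property, we get $R\le C(1+\max_{t\le n}f(t))$.

Choosing $R$ large, we find $t\le n$ with $f(t)\ge2L(\frac12)+2$. Then (\ref{rate}) gives $\lambda\ge1/n$. Hence $\EE[X_t]\ge ct$ for uniformly large $t$. Since $[X_t]/t\le|X_t|/t$ is uniformly integrable, (1) follows.

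For (2), fix $l$. Cut the first $t$ steps into $q=\lfloor t/l\rfloor$ blocks of length $l$ and a remainder. Let $Q$ be the sum of the profiles of the $q$ block products. Pointwise, $\ell(X_t)$ is at most $Q$ plus the profile of the remainder. Since $f(t)\ge\lambda ql$, it follows that
$$\EE\|\ell(X_t)-Q\|_1\le q\,(f(l)-\lambda l)+Cl .$$

We have $\ell_{i,v}(g)\le|g|\,b_v$, where $b_v$ is the sum of the $\ell_{i,v}(s^{\pm1})$ over all $i$ and all $s\in S$, and $\int b\le C$. Each coordinate of $Q$ is a sum of $q$ independent, identically distributed terms. Discarding the blocks of word length greater than $R$ and applying the Cauchy--Schwarz inequality to the rest gives
$$\EE\|Q-\EE Q\|_1\le C\big(R\sqrt q+q\,\EE\big[|X_l|1_{|X_l|>R}\big]\big).$$
Take $l$, then $R$, then $t$ large. This shows that $\EE\|\ell(X_t)-\EE Q\|_1/t$ becomes uniformly as small as we please. So (2) holds with $P_t=\EE\,\ell(X_t)$.
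\end{proof}

The number of elements of small height cannot be bounded uniformly, because the degree of $K$ is unbounded. The next lemma substitutes for such a bound.

\begin{lemma}\label{separator}
For every $\eta>0$ there are uniform constants $q$ and $\theta>0$ such that, for all uniformly large $l$, the following has probability at least $1-\eta$: the only $x\in\rho(\Lambda)$ with
$$[X_{il}^{-1}\,x\,X_{il}]\le\theta l\qquad\text{for }i=0,\dots,q$$
is $x=1$.
\end{lemma}

\begin{proof}
Put $r=\dim\End(\frg)$. We first claim that for all $x,g\in\rho(\Lambda)$ with $x\ne1$,
\begin{equation}\label{blowup}
\max_{a\in S^r}\,[(ag)^{-1}x(ag)]\ge c\,[g]-C([x]+1).
\end{equation}
The span of the matrices $x_a=a^{-1}xa$, for $a\in S^n$, increases with $n$, and it is invariant under $G$ as soon as it fails to increase. So it is invariant when $n=r$. The group $G$ is simple with trivial centre, and $x\ne1$, so $G$ acts faithfully on this span. Thus $g$ is the only element of $G$ carrying the tuple $(x_a)_{a\in S^r}$ to the tuple $(g^{-1}x_ag)_{a\in S^r}$. Lemma \ref{small} bounds its height in terms of the heights of these tuples, which proves (\ref{blowup}).

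Let $Z_i$ be the set of $x\in\rho(\Lambda)$ satisfying the inequalities of the lemma with indices $0,\dots,i$. Let $E_i\subset\End(\frg)$ be its linear span. These spaces decrease with $i$. Condition on the first $il$ steps, and suppose that $Z_i$ contains some $x\ne1$. Put
$$x'=X_{il}^{-1}xX_{il},\qquad y=X_{il}^{-1}X_{(i+1)l}.$$

If $E_{i+1}=E_i$, then $x$ is a linear combination of at most $r$ linearly independent elements of $Z_{i+1}$. By Cramer's rule the coefficients have height at most $C(\theta l+1)\kappa$. Conjugating this linear relation by $X_{(i+1)l}$ gives
\begin{equation}\label{stuck}
[y^{-1}x'y]\le C(\theta l+1).
\end{equation}

On the other hand, write $y=ag$, where $a$ is the product of the first $r$ of its $l$ steps. By Lemma \ref{drift}(1), we have $[g]\ge cl$ with probability at least $c$. Given $g$, the element $a$ realizes the maximum in (\ref{blowup}) for $x'$ with probability at least $p_0^r$. When both happen,
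$$[y^{-1}x'y]\ge cl-C(\theta l+1).$$
This contradicts (\ref{stuck}) if $\theta$ is small and $l$ is large.

So as long as $Z_i\ne\{1\}$, the dimension of $E_i$ drops at the next stage with conditional probability at least $c$. It can drop at most $r$ times. Hence $\PP(Z_q\ne\{1\})\le\eta$ for a uniform $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pin}]
Let $0<\eta<1$, and take $q$ and $\theta$ from Lemma \ref{separator}. Put $l=\lfloor\eta m/q\rfloor$. For $i=0,\dots,q$, put $t_i=m+il\le2m$ and $y_i=X_m^{-1}X_{t_i}$. Let $\delta>0$ be a small uniform constant, to be chosen below. Let $E$ be the event that
\begin{enumerate}
\item[(a)] no $x\ne1$ in $\rho(\Lambda)$ has $[y_i^{-1}xy_i]\le\theta l$ for all $i$;
\item[(b)] $\sigma(X_{t_i},X_{t_i}^{-1}X_n)\le\delta m$ for all $i$;
\item[(c)] $\|\ell(X_{t_i})-P_{t_i}\|_1\le\delta m$ for all $i$.
\end{enumerate}
For uniformly large $m$, condition (a) fails with probability at most $\eta$. Since $n-t_i\ge m$, Lemmas \ref{straight} and \ref{drift}(2) show that the left sides of (b) and (c) have expectation $o(m)$, uniformly and independently of $n$. By Markov's inequality, $\PP(E^c)\le2\eta$ for uniformly large $m$.

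Suppose that two sample paths $X$ and $X'$ lie in $E$, and that they have the same $y_1,\dots,y_q$ and satisfy $\rho(X_n)=\rho(X_n')$. Put $x=\rho(X_m^{-1}X_m')$, so that $\rho(X_{t_i}^{-1}X_{t_i}')=y_i^{-1}xy_i$. Integrating Proposition \ref{local}(4) and using (b) and (c), we find
$$[y_i^{-1}xy_i]\le C(\delta m+1)\qquad(i=0,\dots,q).$$
The constant does not depend on $\delta$. We choose $\delta$ so that the right side is at most $\theta l$ for large $m$. Then (a) forces $x=1$.

Thus on $E$ the element $\rho(X_m)$ is determined by $\rho(X_n)$ and $y_1,\dots,y_q$. The $y_i$ are functions of at most $\eta m$ steps. Using (\ref{gibbs}), we obtain
\begin{align*}
H\big(\rho(X_m)\mid\rho(X_n)\big)&\le\eta m\,H(\mu)+\log2+\PP(E^c)\,H(X_m\mid E^c)\\
&\le C\eta m+\log 2+C\,\EE\big[(1+|X_m|)1_{E^c}\big].
\end{align*}
By the uniform integrability of $|X_m|/m$, this is at most $\epsilon m$ when $\eta$ is small and $m$ is large.
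\end{proof}

\section{Proof of the main theorem}\label{main section}

We now allow $\frg$ to be any semisimple Lie algebra. Only finitely many of these have dimension at most $d^2$. So by Lemma \ref{specialize}(1), Theorem \ref{main} is a consequence of the following statement.

\begin{theorem}\label{admissible}
Let $\rho_i:\Lambda\to\Aut(\frg)$ be admissible representations whose kernels converge to $N$, and let $\mu_i\to\mu$ in $\calP(\Lambda)$. Then $h(\rho_i,\mu_i)\to h(\Lambda/N,\mu)$.
\end{theorem}

\begin{proof}
In view of Lemma \ref{upper}, it suffices to show that $\liminf h(\rho_i,\mu_i)\ge h(\Lambda/N,\mu)$.

The normal subgroups $\rho_i^{-1}(G)$ have bounded index in $\Lambda$, so they are finite in number. Splitting the sequence, we may assume that they all equal one subgroup $\Lambda^0$, which then contains $N$. By Lemma \ref{induce} we may replace $\Lambda$, $\mu_i$ and $\mu$ by $\Lambda^0$, $\mu_i^0$ and $\mu^0$. So we assume that $\rho_i(\Lambda)\subset G$ and $\mu(1)>0$.

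Choose a finite generating set $S\ni1$ in the support of $\mu$. After finitely many terms are discarded, $\calM=\{\mu_i\}$ satisfies the hypotheses of Section \ref{uniform section}. Given $\epsilon>0$, we claim that there is an $m$ such that
\begin{equation}\label{fekete}
h(\rho,\mu')\ge\frac{H(\rho(X_m))}m-\epsilon
\end{equation}
for every $\mu'\in\calM$ and every admissible $\rho:\Lambda\to G$, where the walk has law $\mu'$.

{\bf Case I: $\rho$ is algebraic.} Let $\rho^{(j)}$ be its projections to the simple factors of $G$. Apply Proposition \ref{pin} to each factor, with $\epsilon$ divided by the number of factors. For a uniform $m$ and all $n\ge3m$ we get
$$H\big(\rho(X_m)\mid\rho(X_n)\big)\le\sum_jH\big(\rho^{(j)}(X_m)\mid\rho^{(j)}(X_n)\big)\le\epsilon m .$$
Write $H_n=H(\rho(X_n))$. By independence of the steps, the left side equals $H_m+H_{n-m}-H_n$. So $H_n-H_{n-m}\ge H_m-\epsilon m$ for all $n\ge3m$. Summing over multiples of $m$ gives (\ref{fekete}).

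{\bf Case II: $\rho$ is arbitrary.} Take algebraic representations $\rho_k'$ approximating $\rho$ as in Lemma \ref{specialize}(2). Each $\rho_k'(\Lambda)$ is a quotient of $\rho(\Lambda)$. So Case I gives, with the same $m$,
$$h(\rho,\mu')\ge h(\rho_k',\mu')\ge\frac{H(\rho_k'(X_m))}m-\epsilon .$$
Letting $k\to\infty$ and using Lemma \ref{upper}, we obtain (\ref{fekete}).

Now apply (\ref{fekete}) to $\rho_i$ and $\mu_i$. By Lemma \ref{upper},
$$\liminf_i h(\rho_i,\mu_i)\ge\frac{H(X_mN)}m-\epsilon\ge h(\Lambda/N,\mu)-\epsilon .$$
Since $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{Consequences}

Two published results will be needed for Theorem \ref{poisson}.

The first is the entropy criterion of Kaimanovich and Vershik (\cite[Section 3]{kv}, \cite[Section 4]{ka}). A {\it $\mu$-boundary} is an equivariant quotient of the Poisson boundary, and we regard it as a random variable $\xi$ on the space of paths. If $H(\mu)<\infty$, then the mutual information $I(X_1;\xi)$ is at most the entropy of the walk, with equality exactly when $\xi$ is the whole Poisson boundary.

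The second is the main theorem of \cite{bs}. Suppose that a walk on $\GL_r(\QQ)$ satisfies
$$\sum_p\EE\big(\log^+\|g_1\|_p+\log^+\|g_1^{-1}\|_p\big)<\infty .$$
Then its Poisson boundary is given by the family of its limit flags at all the places $p$ of $\QQ$.

\begin{proof}[Proof of Theorem \ref{poisson}]
Being finitely generated, $\Gamma$ embeds in some $\GL_d(\CC)$. Lemma \ref{specialize} provides algebraic admissible representations $\rho_i$ of $\Gamma$ whose kernels converge to $\{1\}$. The entries of $\rho_i$ lie in a number field, so restriction of scalars gives $\psi_i:\Gamma\to\GL_{r_i}(\QQ)$ with the same kernel.

Let $\mu\in\calP(\Gamma)$. It has finite entropy by (\ref{gibbs}), and its image under each $\psi_i$ satisfies the moment condition above. Put $\xi_i=(\xi_{\psi_i,p})_p$ and $\xi=(\xi_i)_i$. Limit flags depend equivariantly on the path and are unchanged by the time shift, so $\xi$ is a $\mu$-boundary. For every $i$, the two quoted results give
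$$I(X_1;\xi)\ge I(\psi_i(X_1);\xi_i)=h(\psi_i,\mu).$$
By Theorem \ref{admissible}, the right side tends to $h(\Gamma,\mu)$. So $\xi$ is the Poisson boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For each $g\notin N_Y$, the set $Y_g=\{\rho\in Y:\rho(g)=1\}$ is a proper closed subset of $Y$.

Suppose that the exceptional representations in (1) are Zariski-dense in $Y$. Enumerate the elements $g\notin N_Y$. Since $Y$ is irreducible, we may choose an exceptional $\rho_i$ outside the first $i$ of the sets $Y_g$. Then $\ker\rho_i\to N_Y$. Theorem \ref{main} gives $h(\rho_i,\mu)\to h_Y$, a contradiction.

Suppose that (2) fails, so that $h(\rho_i,\mu)$ is strictly decreasing for some radical-free $\rho_i$. Let $Y$ be minimal among the Zariski-closed sets containing $\rho_i$ for infinitely many $i$, and keep only these terms. Then $Y$ is irreducible, and each $Y_g$ contains only finitely many terms. So $\ker\rho_i\to N_Y$, and $h(\rho_i,\mu)\to h_Y$ by Theorem \ref{main}. But each $\rho_i(\Lambda)$ is a quotient of $\Lambda/N_Y$, so $h(\rho_i,\mu)\le h_Y$. A strictly decreasing sequence cannot converge to an upper bound for its terms.
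\end{proof}

Finally, let $A_1,\dots,A_k\in\SL_2(\RR[t])$ be free generators of a free semigroup, and give them positive probabilities with Shannon entropy $H_0$. Call a real number $t$ {\it regular} if the matrices $A_j(t)$ have algebraic entries and generate an unbounded, strongly irreducible group. For such $t$, let $\nu_t$ be the stationary measure on the projective line, and let $\chi_t>0$ be the top Lyapunov exponent.

\begin{corollary}\label{dimension}
For every $\epsilon>0$, all but finitely many regular $t$ satisfy
$$\dim\nu_t\ge\min\Big\{1,\ \frac{H_0-\epsilon}{2\chi_t}\Big\}.$$
\end{corollary}

\begin{proof}
Hochman and Solomyak \cite{hs} proved that for regular $t$ we have $\dim\nu_t=\min\{1,h_t/2\chi_t\}$, where $h_t$ is the entropy of the walk. Passing to the adjoint representation does not change entropy, since the kernel is finite. We obtain representations $\rho_t$ of the free group of rank $k$ in $\PGL_2(\CC)\subset\GL_3(\CC)$. For regular $t$ they have Zariski-dense image in $\PGL_2(\CC)$, and so they are radical-free.

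The closure $Y$ of $\{\rho_t:t\in\CC\}$ is irreducible, and $h_Y=H_0$ because the semigroup is free. A proper closed subset of $Y$ contains $\rho_t$ for only finitely many $t$. Now apply Theorem \ref{generic}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ams} H. Abels, G. Margulis and G. Soifer, Semigroups containing proximal linear maps, {\it Israel J. Math.} 91 (1995), 1--30.

\bibitem{aav} G. Amir, O. Angel and B. Vir\'ag, Amenability of linear-activity automaton groups, {\it J. Eur. Math. Soc.} 15 (2013), 705--730.

\bibitem{bb} O. Becker and E. Breuillard, Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks, preprint.

\bibitem{br} E. Breuillard, A height gap theorem for finite subsets of $\GL_d(\Qbar)$ and nonamenable subgroups, {\it Ann. of Math.} 174 (2011), 1057--1110. Numbering as in arXiv:0804.1391.

\bibitem{bv} E. Breuillard and P. Varj\'u, Entropy of Bernoulli convolutions and uniform exponential growth of linear groups, {\it J. Anal. Math.} 140 (2020), 443--481.

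\bibitem{bs} S. Brofferio and B. Schapira, Poisson boundary of $\GL_d(\QQ)$, {\it Israel J. Math.} 185 (2011), 125--140.

\bibitem{cfft} K. Chawla, B. Forghani, J. Frisch and G. Tiozzo, The Poisson boundary of hyperbolic groups without moment conditions, preprint (2022).

\bibitem{er} A. Erschler, On continuity of range, entropy and drift for random walks on groups, in {\it Random walks, boundaries and spectra}, Progr. Probab. 64, Birkh\"auser, 2011.

\bibitem{ek} A. Erschler and V. Kaimanovich, Continuity of asymptotic characteristics for random walks on hyperbolic groups, {\it Funct. Anal. Appl.} 47 (2013), 152--156.

\bibitem{fs} K. Fujiwara and Z. Sela, The rates of growth in a hyperbolic group, {\it Invent. Math.} 233 (2023), 1427--1470.

\bibitem{gmm} S. Gou\"ezel, F. Math\'eus and F. Maucourant, Entropy and drift in word hyperbolic groups, {\it Invent. Math.} 211 (2018), 1201--1255.

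\bibitem{hs} M. Hochman and B. Solomyak, On the dimension of Furstenberg measure for $\SL_2(\RR)$ random matrix products, {\it Invent. Math.} 210 (2017), 815--875.

\bibitem{ka} V. Kaimanovich, The Poisson formula for groups with hyperbolic properties, {\it Ann. of Math.} 152 (2000), 659--692.

\bibitem{kv} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, {\it Ann. Probab.} 11 (1983), 457--490.

\bibitem{le} F. Ledrappier, Poisson boundaries of discrete groups of matrices, {\it Israel J. Math.} 50 (1985), 319--336.

\bibitem{sh} P. B. Shalen, A generic Margulis number for hyperbolic $3$-manifolds, in {\it Topology and geometry in dimension three}, Contemp. Math. 560, Amer. Math. Soc., 2011.

\bibitem{si} E. Silva, Continuity of asymptotic entropy on wreath products, preprint (2025).

\end{thebibliography}

\end{document}
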